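\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\I}{\mathscr{I}}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title{Chains of operator ideals on spaces with a symmetric basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each countable ordinal $\kappa\geq1$ we construct a reflexive Banach space with a symmetric basis on which the closed operator ideals properly containing the compact operators form a decreasing chain indexed by the ordinals $\al\leq\kappa$. Of any two non-compact operators on this space, one factors through the other. It follows that the number of closed ideals on a space with a symmetric basis can be any integer $n\geq 3$, or $\aleph_0$.
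\end{abstract}

\maketitle

\section{Introduction}

There are few Banach spaces $X$ for which all closed two-sided ideals of the algebra $\mathscr{B}(X)$ of bounded operators can be listed. By the theorems of Calkin \cite{c} and of Gohberg, Markus and Feldman \cite{gmf}, the compact operators form the only non-trivial closed ideal on $c_0$ and on $\ell_p$, $1\leq p<\infty$. The spaces $(\bigoplus_n\ell_2^n)_{c_0}$ and $(\bigoplus_n\ell_2^n)_{\ell_1}$ have two non-trivial closed ideals \cite{llr,lsz}. Longer chains occur on the non-separable spaces $c_0(\Gamma)$ and $\ell_p(\Gamma)$ \cite{daws}. Further separable examples come chiefly from the construction of Argyros and Haydon \cite{ah}. Tarbard \cite{t} obtained in this way arbitrarily long finite chains, and many other Calkin algebras have been realized since, see \cite{mpz,ls}. These spaces are very far from having an unconditional basis.

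An unconditional basis tends to have the opposite effect. It supplies a projection for every subset of $\N$, and restricting a suitable operator to the members of an almost disjoint family then yields $2^{\mathfrak c}$ closed ideals, the largest possible number. This was done by Johnson and Schechtman for $L_p$, $1<p\neq2<\infty$ \cite{js}, and by Freeman, Schlumprecht and Zs\'ak for $\ell_p\oplus\ell_q$ and for spaces of Tsirelson type \cite{fsz}. Manoussakis and Pelczar-Barwacz reached the same number on the Schlumprecht space and the Schreier spaces \cite{mp}. For Lorentz and Garling sequence spaces, partial descriptions of the lattice are given in \cite{kpstt,w}. Counting $\{0\}$ and $\mathscr{B}(X)$, the only values we have found in the literature for the number of closed ideals on an infinite-dimensional separable space with an unconditional basis are $3$, $4$ and $2^{\mathfrak c}$. Whether the value $\mathfrak c$ occurs is asked in \cite{fsz,mp}.

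In this paper we show that every integer $n\geq3$ occurs, that $\aleph_0$ occurs, and that the space can be taken reflexive with a symmetric basis. For each countable ordinal $\kappa\geq1$ we construct such a space $X_\kappa$ whose closed ideals are exactly the members of a chain
\[
\{0\}\subsetneq\mathscr{K}(X_\kappa)\subsetneq\I_\kappa\subsetneq\dots\subsetneq\I_\al\subsetneq\dots\subsetneq\I_1\subsetneq\I_0=\mathscr{B}(X_\kappa)
\]
indexed by ordinals (Theorem \ref{main}). No sums or closures are needed to generate these ideals. If $T$ is non-compact and $\I_\al$ is the smallest of them containing $T$, then every element of $\I_\al$ has the form $BTA$. In particular, all strictly singular operators on $X_\kappa$ are compact, and the complemented subspaces are classified up to complemented embeddings in both directions. We do not settle the question about $\mathfrak c$, see Remark \ref{open}.

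The norm is built in stages indexed by the ordinals $\al\leq\kappa$. Stage $\al$ evaluates long averages and feeds them into finite-dimensional copies of all the earlier stages. Every block sequence that is visible at stage $\al$ then generates complemented copies of arbitrary finite pieces of the space, arranged so that the earlier stages do not link different pieces. An operator whose range is almost invisible at the earlier stages factors through such an arrangement.

Several ingredients have well-known sources. We use an implicit norm in the manner of Tsirelson and Figiel--Johnson \cite{fj}, averages of rapidly increasing sequences as in \cite{sch}, and saturation under constraints, due to Odell and Schlumprecht \cite{os1} and developed in \cite{am}. The idea of forcing prescribed finite-dimensional spaces into block subspaces is from \cite{os2}. The first stage is a symmetrization in the spirit of Davis \cite{d}. A damping factor in the definition excludes the repeated averages that produce the strictly singular operators of \cite{as,mp}.

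Section 2 treats one stage of the construction in abstract form. In Section 3 we define $X_\kappa$ and study its block sequences, and in Section 4 we determine its operator ideals.

\medskip

The scalar field $\K$ is real or complex. We write $y(i)$ for the $i$-th coordinate of a sequence $y$. Moduli, maxima $\vee$, suprema and inequalities of sequences are taken coordinatewise. Intervals of $\N$ are finite and non-empty unless shown otherwise. We denote by $Ey$, $1_{\geq s}y$, etc.\ the restrictions of $y$ to the indicated sets, and we regard $\K^m$ as a subspace of $c_{00}$.

A \emph{lattice seminorm} is a seminorm $\rho$ with $\rho(y)\leq\rho(z)$ whenever $|y|\leq|z|$. It is \emph{$r$-convex} if $\rho((\sum_l|y_l|^r)^{1/r})\leq(\sum_l\rho(y_l)^r)^{1/r}$ for all finite families $(y_l)$. This implies $r'$-convexity for $1\leq r'\leq r$ \cite[II, Prop.~1.d.5]{lt}, and it gives
\begin{equation}\label{nearmax}
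\rho(|y_1|\vee\dots\vee|y_N|)\leq N^{1/r}\max_l\rho(y_l).
\end{equation}
Suprema of $r$-convex lattice seminorms are $r$-convex. So are compositions $\rho((\rho_i(\cdot))_i)$ in which $\rho$ and all $\rho_i$ are $r$-convex. For other standard facts we refer to \cite{lt}.

\section{A saturation scheme}

We first fix the parameters. Put $d_1=1$ and, for $1\leq j\leq m$,
\[
p_m=4^md_m^{2m},\qquad b_{m,0}=1,\qquad b_{m,j}=8^mm^3p_mb_{m,j-1},\qquad d_{m+1}=mp_mb_{m,m}d_m .
\]
Next choose integers $r_{m,j}$ and $N_{m,j}$, $1\leq j\leq m$, along the lexicographic order of the pairs $(m,j)$, so that
\begin{enumerate}
\item[(F1)] the $r_{m,j}$ increase, $r_{m,j}\geq 8^m$, and $N_{m,j}^{1/r_{m',j'}}\leq2$ whenever $(m,j)<_{lex}(m',j')$,
\item[(F2)] $\eta_{m,j}:=b_{m,j}N_{m,j}^{-1/r_{m,j}}\leq 8^{-m}(2mp_m)^{-1}$.
\end{enumerate}
We write $r_m=r_{m,1}$.

\begin{definition}
A \emph{module of index $m$} is a map $\pi_m:\K^m\to\R_+^m$ such that $\xi\mapsto\pi_m(\xi)(i)$ is an $r_i$-convex lattice seminorm for each $i\leq m$, and $\|\pi_m(\xi)\|_\infty\leq p_m\|\xi\|_1$.
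\end{definition}

The zero map is a module. By (F2), every module satisfies
\begin{equation}\label{small}
\|\pi_m(\xi)\|_\infty\leq\tfrac12 8^{-m}t\qquad\text{if } |\xi(j)|\leq\eta_{m,j}t\text{ for all }j\leq m .
\end{equation}

Fix a module $\pi_m$ for each $m\in\N$. For integers $k\geq0$ and non-negative $y\in\ell_1$ we define vectors $Z^k_m(y)=(Z^k_{m,j}(y))_{j\leq m}$ and sequences $Q^ky$ as follows. With $N=N_{m,j}$ and $r=r_{m,j}$ let
\begin{equation}\label{Z}
Z^k_{m,j}(y)=2^{-k/r_m}\,b_{m,j}\sup_{m<E_1<\dots<E_N}\Big(\frac1N\sum_{l=1}^N\|E_lQ^k(E_ly)\|_\infty^r\Big)^{1/r},
\end{equation}
where the $E_l$ are intervals. The \emph{iterates of $y$ at level $k$} are
\begin{equation}\label{iter}
y^{(0)}=y,\qquad y^{(n+1)}=y\vee\sup_m\pi_m\big(Z_m^k(y^{(0)})\vee\dots\vee Z_m^{k+n}(y^{(n)})\big).
\end{equation}
They increase with $n$, and we put
\begin{equation}\label{Q}
\xi_m^k(y)=\sup_nZ_m^{k+n}(y^{(n)}),\qquad Q^ky=\sup_ny^{(n)}=y\vee\sup_m\pi_m(\xi^k_m(y)).
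\end{equation}
For arbitrary $y\in\ell_1$ all these maps are applied to $|y|$.

The definition is not circular. For $y$ supported in $[1,t]$ the coordinates of $Q^ky$ beyond $t$ vanish. The $i$-th coordinate involves only the modules of index $m\geq i$, and \eqref{Z} involves only coordinates larger than $m$. So the formulas determine the coordinates $i=t,t-1,\dots,1$ in turn, for all $k$ and all such $y$ at once. For general $y$, the right side of \eqref{Z} uses $Q^k$ only on finitely supported vectors.

\begin{lemma}\label{basic}
Let $k,n\geq0$ and let $y\in\ell_1$ be non-negative.
\begin{enumerate}
\item $\|Q^ky\|_\infty\leq\|y\|_1$, $\|Q^ky\|_1\leq2\|y\|_1$, and $\|\pi_m(\xi_m^k(y))\|_\infty\leq\frac128^{-m}\|Q^ky\|_1$.
\item The function $y\mapsto(Q^ky)(i)$ is an $r_i$-convex lattice seminorm depending only on $1_{\geq i}y$. The $j$-th coordinate of $\xi^k_m$ is an $r_{m,j}$-convex lattice seminorm. Moreover $Q^{k+1}y\leq Q^ky$, and replacing some modules by $0$ does not increase $Q^ky$ or $\xi_m^k(y)$.
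\item If $y^{(n)}$ is the $n$-th iterate at level $k$, then $Q^{k+n}y^{(n)}\leq Q^ky$ and $\xi_m^{k+n}(y^{(n)})\leq\xi^k_m(y)$. Consequently
\[
Z^{k+n}_{m,j}(y^{(n)})\leq2^{-n/r_m}b_{m,j}\|1_{>m}Q^ky\|_\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\|EQ^{k'}(Ez)\|_\infty\leq\|Ez\|_1$ for all $k'$, all $z$ and all intervals $E>m$. Then $Z^{k'}_{m,j}(z)\leq\eta_{m,j}\|1_{>m}z\|_1$. By \eqref{small}, the $m$-th term of the supremum in \eqref{iter} has sup norm at most $\frac128^{-m}\|1_{>m}y^{(n)}\|_1$, and the same holds for all larger indices. That term has at most $m$ non-zero coordinates, and $\sum_mm8^{-m}<\frac12$. Induction on $n$ gives $\|1_{>m}y^{(n)}\|_1\leq2\|y\|_1$, and hence $(Q^ky)(m)\leq\|y\|_1$. By downward induction on $m$, the first inequality follows for vectors supported in $[1,t]$, for each $t$. The same computation then gives all of (1) for every $y$.

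(2) This follows by the same inductions, on the coordinate and on $n$. For the convexity, note that \eqref{Z} involves only coordinates larger than $m$. These are $r_{m+1}$-convex, and $r_{m+1}\geq r_{m,j}\geq r_i$ for $i\leq m$.

(3) By induction on $n'$, the $n'$-th iterate of $y^{(n)}$ at level $k+n$ is at most $y^{(n+n')}$. This gives the first two inequalities. The last one follows from the first and \eqref{Z}.
\end{proof}

The next estimate is the main tool. It says that the effect of a vector $x$ on some of the modules can be replaced by a vector $w$ dominating their values. The constant does not depend on the number of iterations.

\begin{notation}
For $M\subset\N$ we denote by $Z^k_{m,M}$, $\xi^k_{m,M}$ and $Q^k_M$ the maps obtained when the modules $\pi_m$, $m\in M$, are replaced by $0$.
\end{notation}

\begin{proposition}\label{sep}
Let $x,w\in\ell_1$ be non-negative, and assume that $\pi_m(\xi^k_{m,M}(x))\leq w$ for all $m\in M$. Then
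\[
Q^k(x\vee w)\leq2\,(Q^k_Mx\vee Q^{k+1}w).
\]
In particular $Q^0w\leq2Q^1w$ for every $w$.
\end{proposition}

\begin{proof}
Put $\omega_i=\prod_{l\geq i}8^{1/r_l}\in[1,2]$ and $\omega y=(\omega_iy(i))_i$. We prove the following for all $k$ and $i$.
\begin{enumerate}
\item[$(*_i)$] If the assumption holds on the coordinates $\geq i$, then so does the inequality $Q^k(\omega(x\vee w))\leq\omega(Q_M^kx\vee Q^{k+1}w)$.
\end{enumerate}
Let $y^{(n)}$ be the iterates of $y=\omega(x\vee w)$ at level $k$. Let $w^{(n)}$ be the iterates of $w$ at level $k+1$, and $x^{(n)}$ those of $x$ at level $k$ with the modules in $M$ removed. We derive $(*_i)$ from the statements $(*_{\min E})$ for the pairs $(Ex^{(n)},Ew^{(n)})$, where $E>i$ is an interval. This proves $(*_i)$ first for finitely supported vectors, by downward induction on $i$, and then in general.

We show by induction on $n$ that $y^{(n)}\leq\omega(x^{(n)}\vee w^{(n)})$ on the coordinates $\geq i$. This is clear for $n=0$. Assume it up to $n$, and let $i\leq m<E$. For $m'\in M$ the vector $\pi_{m'}(\xi^{k+n}_{m',M}(Ex^{(n)}))$ vanishes beyond $\max E$. By Lemma \ref{basic}(3) it is at most $w\leq w^{(n)}$ on $E$. So $(*_{\min E})$ applies at level $k+n$ and gives
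\[
\|EQ^{k+n}(Ey^{(n)})\|_\infty\leq\omega_{m+1}\max\big\{\|EQ_M^{k+n}(Ex^{(n)})\|_\infty,\ \|EQ^{k+n+1}(Ew^{(n)})\|_\infty\big\}.
\]
We insert this in \eqref{Z}. One factor $2^{1/r_m}$ is lost through \eqref{nearmax}, and another through the change of level. Hence
\[
Z_m^{k+n}(y^{(n)})\leq4^{1/r_m}\omega_{m+1}\big(Z^{k+n}_{m,M}(x^{(n)})\vee Z_m^{k+n+1}(w^{(n)})\big),
\]
and the same holds for the earlier iterates.

Let $\zeta^y,\zeta^x,\zeta^w$ be the arguments of $\pi_m$ in \eqref{iter} for the three sequences of iterates. For $i\leq i'\leq m$ we have $2^{1/r_{i'}}4^{1/r_m}\omega_{m+1}\leq\omega_{i'}$, so \eqref{nearmax} yields
\[
\pi_m(\zeta^y)(i')\leq\omega_{i'}\max\{\pi_m(\zeta^x)(i'),\ \pi_m(\zeta^w)(i')\}.
\]
The second term is at most $w^{(n+1)}(i')$. The first is at most $x^{(n+1)}(i')$ if $m\notin M$, and at most $w(i')$ if $m\in M$. This completes the induction. The proposition follows from $(*_1)$, and its last assertion is the case $x=0$, $M=\emptyset$.
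\end{proof}

\section{The spaces $X_\kappa$}

\subsection{Basic definitions and properties}

Fix a countable ordinal $\kappa\geq1$. Choose functions $c:\N\to[0,\kappa]$ and $s:\N\to\N$ such that
\begin{enumerate}
\item[(C1)] $s(m)\leq m$, $c(m)\in\{c(1),\dots,c(s(m))\}$, and $s(m)=m$ whenever $c(m)=0$,
\item[(C2)] $c^{-1}(0)$ is infinite, and for each $1\leq\al\leq\kappa$ and all large $s$ there are infinitely many $m$ with $c(m)=\al$ and $s(m)=s$.
\end{enumerate}
We call $c(m)$ the \emph{colour} of $m$. To obtain such functions, let each colour appear infinitely often at odd $m$, with $s(m)=m$, and use the even numbers to meet (C2).

We now define a module $\pi_m$ and a map $\xi_m=(\xi_{m,j})_{j\leq m}:c_{00}\to\R_+^m$ for each $m$, by transfinite recursion on its colour. For $1\leq\al\leq\kappa+1$ we write
\begin{equation}\label{V}
V_\al x=\sup_{c(m)<\al}\pi_m(\xi_m(x)),\qquad g_m(x)=\|\pi_m(\xi_m(x))\|_\infty .
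\end{equation}

\emph{Stage $0$.} Let $(x_i^*)$ be the decreasing rearrangement of $|x|$. For $c(m)=0$ put
\[
\pi_m(\xi)=\|\xi\|_\infty e_m,\qquad \xi_{m,j}(x)=b_{m,j}\Big(\frac1{N_{m,j}}\sum_{i\leq N_{m,j}}(x_i^*)^{r_{m,j}}\Big)^{1/r_{m,j}}.
\]

\emph{Stage $\al\geq1$.} For $s\in\N$ let $\ga=\ga(\al,s)$ be the largest element of $\{0,c(1),\dots,c(s-1)\}$ that is smaller than $\al$. Put
\[
\sigma_{\al,s}(x)=\begin{cases}\|x\|_\infty&\text{if }\ga=0,\\ \max\{\|x\|_\infty,\|1_{\geq s}V_{\ga+1}x\|_\infty\}&\text{if }\ga\geq1.\end{cases}
\]
For $m$ with $c(m)=\al$ and $s=s(m)$ define
\begin{equation}\label{module}
\pi_m(\xi)=1_{[s,m]}V_\al\xi\ \vee\ p_s\sigma_{\al,s}(\xi)e_s\ \vee\ \|\xi\|_\infty e_m,\qquad\xi\in\K^m .
\end{equation}
Let $Q^k_\al$, $Z^k_m$ and $\xi^k_m$ be the maps of Section 2 for these modules, with the modules of all other colours replaced by $0$. Put $\xi_m(x)=\xi_m^0(V_\al x)$. By \eqref{Q}, we have $V_{\al+1}=Q^0_\al V_\al$.

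The stages $\al,\dots,\kappa$ can be applied to any $y\in\ell_1$ in place of $V_\al x$, taking suprema at limit ordinals. We denote by $\|y\|_{[\al]}$ the sup norm of the result, and we put $\|y\|_{[\kappa+1]}=\|y\|_\infty$. Thus $\|y\|_{[\al]}=\|Q_\al^0y\|_{[\al+1]}$.

\begin{lemma}\label{recursion}
The maps \eqref{module} are modules. The $i$-th coordinate of $V_\al$ is an $r_i$-convex lattice seminorm and $\xi_{m,j}$ is an $r_{m,j}$-convex one, and both are invariant under permutations. Moreover $\|\cdot\|_{[\al]}$ is a lattice norm, and
\begin{equation}\label{l1}
g_m(x)\leq8^{-m}\|x\|_1,\qquad\|y\|_\infty\leq\|y\|_{[\al]}\leq\|y\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
We use transfinite induction. Suppose that $w$ is obtained from $y$ by consecutive stages of positive colour. Then $w$ is the supremum of $|y|$ and of one value of each module involved. By Lemma \ref{basic}(1), the value of $\pi_m$ has sup norm at most $\frac128^{-m}\|w\|_1$. That lemma keeps $\|w\|_1$ finite at successor stages, and then the bound just stated gives $\|w\|_1\leq2\|y\|_1$. This inequality passes to limit stages. So the value of $\pi_m$ has sup norm at most $8^{-m}\|y\|_1$, and $\|w\|_\infty\leq\|y\|_1$.

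For $c(m)=0$ we have $g_m(x)\leq8^{-m}\|x\|_1$ by \eqref{small}. Thus $\|V_1x\|_1\leq\|x\|_1$, and the previous paragraph applies to $y=V_1x$. In particular $\|V_\al\xi\|_\infty\leq\|\xi\|_1$, which is the bound required of \eqref{module}. The convexity statements follow from Lemma \ref{basic}(2), since $\sigma_{\al,s}$ is $r_s$-convex. Invariance under permutations is inherited from stage $0$.
\end{proof}

\begin{definition}
The space $X=X_\kappa$ is the completion of $c_{00}$ in the norm
\[
\|x\|=\max\{\|x\|_\infty,\ \sup_mg_m(x)\}=\max\{\|x\|_\infty,\ \|V_\al x\|_{[\al]}\},
\]
where $1\leq\al\leq\kappa+1$ is arbitrary. We define seminorms on $X$ by $\nu_0(x)=\|x\|_\infty$ and
\[
\nu_\al(x)=\max\{\|x\|_\infty,\|V_{\al+1}x\|_\infty\}\qquad(1\leq\al\leq\kappa).
\]
\end{definition}

The unit vectors form a normalized $1$-symmetric basis of $X$. The seminorms $\nu_\al$ increase with $\al$, the last of them is the norm, and $\sigma_{\al,s}\leq\nu_{\ga(\al,s)}$. For every $m$ we have $\|\xi_m(x)\|_\infty\leq g_m(x)$.

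The module $\pi_m$ takes values supported in $[s(m),m]$. By (C1), only the colours $c(1),\dots,c(s-1)$ affect the coordinates below $s$. Hence
\begin{equation}\label{low}
1_{<s}V_\al=1_{<s}V_{\ga(\al,s)+1}.
\end{equation}

\begin{notation}
Given $M\subset\N$, we may repeat the construction with the modules $\pi_m$, $m\in M$, replaced by $0$ and all other modules left unchanged. We denote the resulting objects by $\xi^M_m$, $g^M_m$ and $\|\cdot\|_M$. They are dominated by the original ones.
\end{notation}

\begin{lemma}\label{est}
Let $x\in c_{00}$, $m,s\in\N$, $M\subset\N$ and $1\leq\al\leq\kappa+1$.
\begin{enumerate}
\item $\sum_{i>m}i\,g_i(x)\leq2^{-m}m^{-1}\|x\|_1$. In particular $\|1_{>m}V_\al\xi\|_1\leq2^{-m}\|\xi\|_\infty$ for $\xi\in\K^m$.
\item $\xi^M_{m,j}(x)\leq b_{m,j}\max\{\|x\|_\infty,\sup_{i>m}g^M_i(x)\}$, and
\[
\|x\|_M\leq d_m\max\{\|x\|_\infty,\sup_{i\geq m}g_i^M(x)\}.
\]
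\item $\|V_\al x\|_\infty\leq d_s^{2s}\max\{\|x\|_\infty,\|1_{\geq s}V_\al x\|_\infty\}$. If $\al\leq\kappa$, then also
\[
\|1_{<s}V_\al x\|_1\leq2^{-s}p_s\sigma_{\al,s}(x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from \eqref{l1}, since $\sum_{i>m}i8^{-i}\leq m8^{-m}\leq 2^{-m}m^{-1}$.

(2) The first inequality is clear for colour $0$. For the other colours it follows from Lemma \ref{basic}(3), because coordinates larger than $m$ come only from modules of larger index. It gives $g_m^M(x)\leq(d_{m+1}/d_m)\max\{\|x\|_\infty,\sup_{i>m}g^M_i(x)\}$, and iterating this proves the second inequality.

(3) We may assume $s\geq2$. Let $h=\max\{\|x\|_\infty,\|1_{\geq s}V_\al x\|_\infty\}$, and let $n\leq s-1$ be the number of colours in $[1,\al)$ that occur among $c(1),\dots,c(s-1)$. We prove $\|V_\al x\|_\infty\leq d_s^{2n+1}h$ for all $x$ and $\al$ by induction on $n$. By (2), applied with $M=\{m:c(m)\geq\al\}$, it suffices to show that $g_m(x)\leq d_s^{2n}h$ whenever $m\geq s$ and $c(m)<\al$.

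If $s(m)\geq s$, then $g_m(x)\leq h$. Otherwise $\beta=c(m)$ is one of the $n$ colours just counted. Put $\xi=\xi_m(x)$. By \eqref{module} and (1), both $\|\xi\|_\infty$ and $\|1_{\geq s}V_\beta\xi\|_\infty$ are at most $h$. The inductive hypothesis gives $\|V_\beta\xi\|_\infty\leq d_s^{2n-1}h$. Therefore $g_m(x)\leq p_{s-1}d_s^{2n-1}h\leq d_s^{2n}h$.

For the last inequality we use \eqref{low}. Each coordinate of $V_\al x$ below $s$ is at most $d_s^{2s}\sigma_{\al,s}(x)$. This holds by what we have just proved if $\ga(\al,s)\geq1$, and by the definition of stage $0$ if $\ga(\al,s)=0$. Finally, $sd_s^{2s}\leq2^{-s}p_s$.
\end{proof}

\subsection{Block sequences}

We first show that the norm of a sequence of vectors with small coordinates cannot be carried by a fixed finite set of coordinates of $V_\al$. This is where the damping factor $2^{-k/r_m}$ in \eqref{Z} is used.

\begin{proposition}\label{escape}
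Let $1\leq\al\leq\kappa+1$, and let $\lim_n$ denote the limit along a fixed free ultrafilter. Suppose that $(x_n)\subset c_{00}$ satisfies $\sup_n\|V_\al x_n\|_\infty<\infty$ and
\[
\lim_n\|x_n\|_\infty=0,\qquad\lim_{s\to\infty}\lim_n\|1_{\geq s}V_\al x_n\|_\infty=0 .
\]
Then $\lim_n\|V_\al x_n\|_\infty=0$.
\end{proposition}

\begin{proof}
It suffices to prove that each coordinate of $V_\al x_n$ tends to $0$. This is clear for $\al=1$, and the limit step of an induction on $\al$ follows from \eqref{low}. Assume the statement for $\al$, and let $(x_n)$ satisfy the hypotheses for $\al+1$. Put $y_n=V_\al x_n$ and $Q=Q_\al^0$. By the inductive hypothesis, $\lim_n\|y_n\|_\infty=0$. We must show that $b=\lim_n\|Qy_n\|_\infty$ is $0$.

\emph{Step 1. If $c(m_n)=\al$ and $\lim_nm_n=\infty$, then $\lim_ng_{m_n}(x_n)=0$.}

If $\lim_ns(m_n)=\infty$, this follows from the hypothesis. So we may assume that $s(m_n)=s$ for all $n$. Put $\zeta_n=\xi_{m_n}(x_n)$. Then $\|\zeta_n\|_\infty\leq(Qy_n)(m_n)$, which tends to $0$. By \eqref{module} and Lemma \ref{est}(1), for $s'\geq s$ we have
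\[
\|1_{\geq s'}V_\al\zeta_n\|_\infty\leq\max\{\|1_{\geq s'}Qy_n\|_\infty,\|\zeta_n\|_\infty\}.
\]
By Lemma \ref{est}(3), the sequence $(\|V_\al\zeta_n\|_\infty)_n$ is bounded. The inductive hypothesis therefore applies to $(\zeta_n)$ and gives $\lim_n\|V_\al\zeta_n\|_\infty=0$. Since $g_{m_n}(x_n)\leq p_s\max\{\|V_\al\zeta_n\|_\infty,\|\zeta_n\|_\infty\}$, Step 1 follows.

\emph{Step 2. Let $y_n^{(k)}$ be the iterates of $y_n$ at level $0$. Then for all $k$ and $j$, and all $m$ of colour $\al$,}
\begin{equation}\label{fake}
\lim_nZ^k_{m,j}(y_n^{(k)})\leq2\eta_{m,j}b .
\end{equation}

Assume this for all smaller values of $k$. By \eqref{small}, the value of $\pi_m$ in the formula for $y_n^{(k)}$ has, in the limit, sup norm at most $8^{-m}b$. By Step 1, modules whose indices tend to infinity contribute nothing. So $\lim_ny_n^{(k)}(i)\leq8^{-i}b$ for every $i$.

For each $n$ choose intervals $E_{1,n}<\dots<E_{N,n}$ that attain the supremum in \eqref{Z} up to $1/n$, and take the limits of their endpoints in $\N\cup\{\infty\}$. We estimate the limits of the terms $\|E_{l,n}Q^k_\al(E_{l,n}y_n^{(k)})\|_\infty$ in three groups.
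\begin{itemize}
\item The terms for which both endpoints have finite limits add up to at most $\sum_i8^{-i}b\leq b$, by Lemma \ref{basic}(1).
\item At most one interval has a finite left limit and an infinite right limit. Its term is at most $b$, by Lemma \ref{basic}(3).
\item Every other term is at most $\|1_{\geq\min E_{l,n}}Qy_n\|_\infty$, which tends to $0$.
\end{itemize}
This proves \eqref{fake}.

By Lemma \ref{basic}(3), $Z^k_{m,j}(y_n^{(k)})\leq2^{-k/r_m}b_{m,j}\|Qy_n\|_\infty$, so the supremum over $k$ commutes with $\lim_n$. Hence $\lim_n\xi_{m,j}(x_n)\leq2\eta_{m,j}b$, and $\lim_ng_m(x_n)\leq8^{-m}b$ for each $m$ of colour $\al$. Together with Step 1 this gives $b\leq b/8$, so $b=0$.
\end{proof}

The next two lemmas give lower and upper estimates for sums of $N_{m,j}$ terms of a block sequence.

\begin{lemma}\label{lower}
Let $0\leq\al\leq\kappa$, and let $(z_n)$ be a bounded block sequence with $\inf_n\nu_\al(z_n)>0$. If $\al\geq1$, assume also that $\|z_n\|_\infty\to0$. After passing to a subsequence, there are $\de>0$ and functionals $f_n$ with $\supp f_n\subset\supp z_n$ and $f_n(z_n)=\de$ that have the following property. If $c(m)=\al$, $j\leq m$, $N=N_{m,j}$ and $m<n_1<\dots<n_N$, then the functional $f=b_{m,j}N^{-1}\sum_lf_{n_l}$ satisfies
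\[
|f(z)|\leq\xi_{m,j}(z)\quad\text{if }\al=0,\qquad |f(z)|\leq Z^0_{m,j}(V_\al z)\leq\xi_{m,j}(z)\quad\text{if }\al\geq1,
\]
for all $z\in c_{00}$. In particular $\|\sum_lz_{n_l}\|\geq b_{m,j}\de$.
\end{lemma}

\begin{proof}
For $\al=0$, take suitable multiples of coordinate functionals. Let $\al\geq1$. By Proposition \ref{escape} we may assume that $(V_{\al+1}z_n)(i_n)>\de$ for some $\de>0$ and some $i_n\to\infty$. By Lemma \ref{basic}(1) and (2), there are intervals $E_n$ with $\min E_n=i_n$ such that the lattice seminorms
\[
\rho_n(z)=\big(Q^0_\al(E_nV_\al z)\big)(i_n)
\]
satisfy $\rho_n(z_n)>\de$. Pass to a subsequence along which the $E_n$ are successive. By the Hahn--Banach theorem there are functionals $f_n$, supported in $\supp z_n$, with $|f_n|\leq\rho_n$ and $f_n(z_n)=\de$. Now use the intervals $E_{n_l}$ in \eqref{Z}.
\end{proof}

\begin{lemma}\label{upper}
Let $(x_n)$ be a block sequence in the unit ball of $X$, let $j\leq m$ and put $N=N_{m,j}$. There are $n_1<\dots<n_N$ such that $u=\sum_lx_{n_l}$ satisfies
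\begin{enumerate}
\item $g_i(u)\leq6$ for all $i>m$,
\item $\xi_{m,j'}(u)\leq6b_{m,j'}$ for $j'\leq j$, and $\xi_{m,j'}(u)\leq2$ for $j<j'\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\xi_i(x_n)$ converges for every $i$, say to $\bar\xi_i$. Then $\|\pi_i(\bar\xi_i)\|_\infty\leq1$. Put $i_0=m$ and choose $n_1,i_1,n_2,i_2,\dots$, each of the two sequences increasing, so that
\[
\|\pi_i(\xi_i(x_{n_l})-\bar\xi_i)\|_\infty\leq1/N\ \text{ for }i\leq i_{l-1},\qquad g_i(x_{n_l})\leq1/N\ \text{ for }i>i_l .
\]
The second condition can be met by \eqref{l1}. Let $i>m$, and let $l$ be such that $i_{l-1}<i\leq i_l$; if $i>i_N$, take $l=N$. By (F1) and \eqref{nearmax},
\[
\tfrac12\xi_i(u)\leq\max_{l'\leq N}\xi_i(x_{n_{l'}})\leq\xi_i(x_{n_l})+\bar\xi_i+\sum_{l'<l}\xi_i(x_{n_{l'}})+\sum_{l<l'\leq N}|\xi_i(x_{n_{l'}})-\bar\xi_i| .
\]
Applying $\pi_i$ gives (1). The first part of (2) follows from (1) and Lemma \ref{est}(2). The second part follows from (F1) and \eqref{nearmax}, since $\xi_{m,j'}(x_n)\leq1$.
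\end{proof}

\begin{corollary}
The space $X$ is reflexive.
\end{corollary}

\begin{proof}
The norm is $r_1$-convex, so no block sequence is equivalent to the unit vector basis of $\ell_1$. Every normalized block sequence has a subsequence to which Lemma \ref{lower} applies, with $\al=0$ or with $\al=\kappa$. So none is equivalent to the unit vector basis of $c_0$. As the basis is unconditional, James's theorem applies.
\end{proof}

\section{Operator ideals}

\subsection{The ideals $\I_\al$}

\begin{definition}
For $0\leq\al\leq\kappa+1$ let $\I_\al$ be the set of $T\in\mathscr{B}(X)$ such that $\nu_\ga(Tx_n)\to0$ for every $\ga<\al$ and every weakly null sequence $(x_n)$.
\end{definition}

Thus $\I_0=\mathscr{B}(X)$ and $\I_{\kappa+1}=\mathscr{K}(X)$. Every non-compact operator belongs to $\I_\al\setminus\I_{\al+1}$ for exactly one $\al\leq\kappa$. By weak compactness of the unit ball,
\begin{equation}\label{tail}
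\lim_{t\to\infty}\sup_{\|x\|\leq1}\nu_\ga(1_{>t}Rx)=0\qquad\text{for }R\in\I_\al\text{ and }\ga<\al .
\end{equation}

\begin{proposition}\label{ideal}
Let $0\leq\al\leq\kappa$ and $S\in\mathscr{B}(X)$. If $(x_n)$ is weakly null and $\nu_\al(x_n)\to0$, then $\nu_\al(Sx_n)\to0$. Consequently, each $\I_\al$ is a closed two-sided ideal.
\end{proposition}

\begin{proof}
We treat $\al=0$ first, so that for $\al\geq1$ we may use $\|Sx_n\|_\infty\to0$. Suppose that the conclusion fails. After scaling, passing to a subsequence and perturbing, we may assume that $(x_n)$ is a block sequence in the unit ball. We may also assume that $\sum_n\|Sx_n-z_n\|\leq1$ for a block sequence $(z_n)$ that satisfies the conclusion of Lemma \ref{lower}.

Fix $m$ of colour $\al$. Apply Lemma \ref{upper} with $j=1$ to a far tail of $(x_n)$, and let $u$ be the resulting sum. We have $g_m\leq\nu_\al$ if $\al\geq1$, and $g_m\leq b_{m,m}\nu_0$ if $\al=0$. So we may assume that $g_m(u)\leq1$. By Lemma \ref{est}(2), $\|u\|\leq6d_m$. On the other hand, $\|Su\|\geq b_{m,1}\de-1$. Since $b_{m,1}/d_m\to\infty$, this contradicts the boundedness of $S$.

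This shows that $\I_\al$ is invariant under left multiplication. It is clearly a closed right ideal.
\end{proof}

The last step of the following proof is the familiar argument for symmetric bases, cf.\ \cite{cl}.

\begin{proposition}\label{top}
If $T\notin\I_1$, then the identity of $X$ factors through $T$.
\end{proposition}

\begin{proof}
There is a block sequence $(x_n)$ in the unit ball with $\inf_n\|Tx_n\|_\infty>0$. Suppose that $\|Te_j\|_\infty\to0$. As $\|e_1+\dots+e_k\|\to\infty$, for each $\varepsilon>0$ the number of coordinates of $x_n$ of modulus above $\varepsilon$ is bounded in $n$. Cutting at a level that tends to $0$ slowly enough, we can split $x_n$ into disjointly supported parts $x_n'+x_n''$ with $\|Tx_n'\|_\infty\to0$ and $\|x_n''\|_\infty\to0$. Proposition \ref{ideal} gives $\|Tx_n''\|_\infty\to0$, a contradiction.

Hence there are $\de>0$ and increasing sequences $(i_n)$, $(j_n)$ with $|(Te_{j_n})(i_n)|\geq\de$. The basis and its biorthogonal functionals are weakly null, so we may assume that $\sum_{n\neq n'}|(Te_{j_{n'}})(i_n)|<\de$. The operators defined by $Ae_n=e_{j_n}$ and $Bz=\sum_nz(i_n)e_n$ are bounded by symmetry, and $BTA$ is invertible.
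\end{proof}

\subsection{Factorization of operators}

\begin{proposition}\label{factor}
Let $1\leq\al\leq\kappa$ and $R\in\I_\al$. Let $(x_n)$ be a block sequence in the unit ball of $X$, and let $(z_n)$, $(f_n)$ and $\de$ satisfy the conclusion of Lemma \ref{lower} for $\al$. Then there are a Banach space $Y$ and operators $A:Y\to X$ and $B:X\to Y$, with $\|A\|\leq20$ and $\|B\|\leq2$, such that
\begin{enumerate}
\item $R$ factors through $Y$,
\item $BTA=\de\,\mathrm{Id}_Y$ for every $T\in\mathscr{B}(X)$ with $Tx_n=z_n$, $n\in\N$,
\item if $x_n=z_n$ for all $n$, then $\de^{-1}AB$ is a projection in $\I_\al\setminus\I_{\al+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the modules and the vectors.}
Take $m_{-1}<m_0$ so large that (C2) applies to $\al$ and every $s>m_{-1}$. We choose recursively a partition of $\N$ into intervals $F_1<F_2<\cdots$, indices $m_1<m_2<\cdots$, and vectors $u_i$ and functionals $\varphi_i$ for $i\in\N$. We write $s_n=m_{n-2}+1$.

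At step $n$ the numbers $s_n$ and $s_{n+1}$ are known. By \eqref{tail} we can choose $F_n$ so that
\begin{equation}\label{choiceF}
p_{s_{n+1}}\sigma_{\al,s_{n+1}}(Ey)\leq2^{-n-1}\|x\|\qquad\text{for }y=Rx,\ x\in X,\text{ and all intervals }E>F_n .
\end{equation}
Next choose $m_n>m_{n-1}$ with $c(m_n)=\al$, $s(m_n)=s_n$ and $m_n\geq\#F_n$. If $n\geq2$, we also require
\begin{equation}\label{choicem}
2^{1-m_n}\sum_{i\in F_{n-1}}\|u_i\|_1\leq2^{1-n}.
\end{equation}
Now let $m=m_n$, let $i$ be the $j$-th element of $F_n$, and put $N=N_{m,j}$. By Lemma \ref{upper}, choose $n_1<\dots<n_N$, larger than $m$ and than all indices of $(x_n)$ used before. Define
\[
u_i=b_{m,j}^{-1}\sum_lx_{n_l},\qquad\varphi_i=b_{m,j}N^{-1}\sum_lf_{n_l}.
\]
If $Tx_n=z_n$ for all $n$, then $\varphi_i(Tu_i)=\de$, and $\varphi_i(Tu_{i'})=0$ for $i'\neq i$.

\emph{Step 2: the space $Y$.}
For $y\in c_{00}$ let $y_n\in\K^{m_n}$ be the block $F_ny$, shifted to start at the first coordinate. Put
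\[
\Pi y=\sup_n\pi_{m_n}(y_n),\qquad\|y\|_Y=\|\Pi y\|_{[\al]},
\]
and let $Y$ be the completion of $c_{00}$ in this norm. Note that $\|y\|_\infty\leq\|\Pi y\|_\infty\leq\|y\|_Y$.

By symmetry $V_\al y\leq\sum_nV_\al y_n$. Each integer lies in at most two of the intervals $[s_n,m_n]$, so by \eqref{module},
\[
V_\al y\leq2\,\Pi y+\sum_n\big(1_{<s_n}V_\al y_n+1_{>m_n}V_\al y_n\big).
\]
By Lemma \ref{est}(1) and (3), the last sum has $\ell_1$-norm at most $\sum_n(2^{-s_n}+2^{-m_n})\|\Pi y\|_\infty\leq2\|\Pi y\|_\infty$. With \eqref{l1} this gives $\|y\|\leq4\|y\|_Y$.

In the other direction, $V_\al y_n\leq V_\al y$ for each $n$. So \eqref{module} and \eqref{l1} give
\begin{equation}\label{Yupper}
\|y\|_Y\leq\|y\|+2\sum_np_{s_n}\sigma_{\al,s_n}(y_n).
\end{equation}
By \eqref{choiceF} and \eqref{Yupper}, the basis expansion of $Rx$ converges in $Y$ for each $x\in X$, and this defines a bounded operator from $X$ to $Y$. Composing it with the formal identity $Y\to X$ proves (1).

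\emph{Step 3: the operator $B$.}
For $z\in c_{00}$ put $Bz=\sum_i\varphi_i(z)e_i$. By Lemma \ref{lower}, $|(Bz)_n|\leq Z^0_{m_n}(V_\al z)$. Hence $\Pi Bz\leq w$, where $w$ is the first iterate of $V_\al z$ at level $0$. By Proposition \ref{sep} and Lemma \ref{basic}(3),
\[
Q_\al^0w\leq2Q_\al^1w\leq2Q_\al^0V_\al z .
\]
Applying $\|\cdot\|_{[\al+1]}$ gives $\|Bz\|_Y\leq2\|z\|$.

\emph{Step 4: the operator $A$.}
For $y\in c_{00}$ put $Ay=\sum_iy(i)u_i$. Let $M=\{m_n:n\geq1\}$ and $a=\sup_{m\in M}\pi_m(\xi_m^M(Ay))$. Apply Proposition \ref{sep} to $V_\al Ay$ and $a$, and then take the norm $\|\cdot\|_{[\al+1]}$. This gives
\begin{equation}\label{Aest}
\|Ay\|\leq2\|Ay\|_M+2\|a\|_{[\al]}.
\end{equation}

Let $i$ be the $j$-th element of $F_n$, and write $m=m_n$ and $u=b_{m,j}u_i$. Since $m\in M$, Lemmas \ref{upper}(1) and \ref{est}(2) give $\|u\|_M\leq6d_m$. We estimate the values of the modules in $M$ on $u$ in three groups.
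\begin{itemize}
\item For $m'<m$, Lemma \ref{est}(2) gives $\|\pi_{m'}(\xi^M_{m'}(u))\|_\infty\leq d_{m'+1}\|u\|_M\leq6d_m^2$. The $\ell_1$-norms of these vectors add up to at most $6m^2p_m$.
\item By Lemma \ref{upper}(2), $\xi^M_m(u)\leq6b_{m,j}e_j+\theta$, where $\theta\geq0$ and $\|\theta\|_\infty\leq6b_{m,j-1}$. Here $\|\pi_m(\theta)\|_1\leq6m^2p_mb_{m,j-1}$.
\item By Lemma \ref{est}(1), the vectors $\pi_{m'}(\xi^M_{m'}(u))$, $m'\geq m_{n+1}$, have $\ell_1$-norms adding up to at most $2^{1-m_{n+1}}\|u\|_1$.
\end{itemize}
Define
\[
a_i=b_{m,j}^{-1}\Big(\pi_m(\theta)+\sum_{m'\in M\setminus\{m\}}\pi_{m'}(\xi^M_{m'}(u))\Big).
\]
By the definition of $b_{m,j}$,
\[
\|u_i\|_M+\|a_i\|_1\leq\frac{18m^2p_mb_{m,j-1}}{b_{m,j}}+2^{1-m_{n+1}}\|u_i\|_1=\frac{18}{m8^m}+2^{1-m_{n+1}}\|u_i\|_1 .
\]
Summing over $i$ and using \eqref{choicem}, we obtain
\begin{equation}\label{errors}
\sum_i\big(\|u_i\|_M+\|a_i\|_1\big)\leq4 .
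\end{equation}
All the maps involved are monotone and sublinear. Therefore $\|Ay\|_M\leq\|y\|_\infty\sum_i\|u_i\|_M$ and $a\leq6\,\Pi y+\|y\|_\infty\sum_ia_i$. Now \eqref{Aest}, \eqref{errors} and \eqref{l1} give $\|Ay\|\leq20\|y\|_Y$. Assertion (2) follows from the last sentence of Step 1.

\emph{Step 5: the projection.}
Assume that $x_n=z_n$ for all $n$. By (2) with $T=\mathrm{Id}_X$, the operator $P=\de^{-1}AB$ is a projection. We have $Pz=\de^{-1}\sum_i\varphi_i(z)u_i$ and $\|\varphi_i\|\leq1$. For $\ga<\al$ we have $\nu_\ga(u_i)\leq\|u_i\|_M$, and these numbers are summable by \eqref{errors}. Dominated convergence shows that $P\in\I_\al$.

Let $i_n=\min F_n$. Then $\xi_{m_n,1}(u_{i_n})\geq\varphi_{i_n}(u_{i_n})=\de$, so $\nu_\al(u_{i_n})\geq\de p_{s_n}$ by \eqref{module}. By \eqref{Yupper}, $\|u_{i_n}\|\leq20\|e_{i_n}\|_Y\leq60p_{s_n}$. Thus $(u_{i_n}/p_{s_n})_n$ is a weakly null sequence that is fixed by $P$ and on which $\nu_\al\geq\de$. Hence $P\notin\I_{\al+1}$.
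\end{proof}

\subsection{The lattice of closed ideals}

\begin{theorem}\label{main}
Let $\kappa\geq1$ be a countable ordinal. The space $X_\kappa$ is reflexive, has a $1$-symmetric basis, and has the following properties.
\begin{enumerate}
\item For each $\al\leq\kappa$ the set $\I_\al\setminus\I_{\al+1}$ contains a projection.
\item If $\al\leq\kappa$ and $T\in\I_\al\setminus\I_{\al+1}$, then $\I_\al=\{BTA:A,B\in\mathscr{B}(X_\kappa)\}$.
\item Every two-sided ideal of $\mathscr{B}(X_\kappa)$ that contains a non-compact operator equals $\I_\al$ for some $\al\leq\kappa$.
\end{enumerate}
Consequently, the closed ideals of $\mathscr{B}(X_\kappa)$ are $\{0\}$, $\mathscr{K}(X_\kappa)$ and the strictly decreasing ideals $\I_\al$, $0\leq\al\leq\kappa$.
\end{theorem}

\begin{proof}
(1) For $\al=0$ take the identity. Let $\al\geq1$. For $m$ of colour $0$ put $v_m=e_1+\dots+e_{N_{m,m}}$. Then $g_m(v_m)=b_{m,m}$. By symmetry and Lemmas \ref{upper} and \ref{est}(2), $\|v_m\|_{\{m\}}\leq6d_m$. Since $\|e_m\|_{[1]}\leq1$, it follows that
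\[
\|v_m\|\leq\|v_m\|_{\{m\}}+b_{m,m}\leq2b_{m,m}.
\]
Successive shifts of the vectors $v_m/(2b_{m,m})$ therefore form a block sequence $(x_n)$ in the unit ball with $\|x_n\|_\infty\to0$ and $\nu_\al(x_n)\geq\frac12$. Apply Lemma \ref{lower}, and then Proposition \ref{factor}(3) with $R=0$.

(2) One inclusion is Proposition \ref{ideal}. For $\al=0$ the other is Proposition \ref{top}. Let $\al\geq1$ and $R\in\I_\al$. Since $T\in\I_1$ and $T\in\I_\al\setminus\I_{\al+1}$, there is a weakly null sequence $(x_n)$ with $\inf_n\nu_\al(Tx_n)>0$ and $\|Tx_n\|_\infty\to0$. We may assume that $(x_n)$ is a seminormalized block sequence in the unit ball. We may also assume that $\sum_n\|Tx_n-z_n\|<\infty$ for a block sequence $(z_n)$ satisfying the conclusion of Lemma \ref{lower} with some $\de>0$.

After discarding finitely many terms, there is an operator $K$ with $\|K\|<\de/40$ and $(T+K)x_n=z_n$ for all $n$. Let $Y$, $A$ and $B$ be given by Proposition \ref{factor}. Then $BTA=\de\,\mathrm{Id}_Y-BKA$ is invertible. So the identity of $Y$ factors through $T$, and therefore so does $R$.

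(3) Let $\al$ be the least ordinal such that the ideal meets $\I_\al\setminus\I_{\al+1}$. Then the ideal is contained in $\I_\al$, and it contains $\I_\al$ by (2).

Finally, since $X_\kappa$ has a basis, every non-zero closed ideal contains $\mathscr{K}(X_\kappa)$.
\end{proof}

\begin{corollary}
For every integer $n\geq3$, and for $n=\aleph_0$, there is a reflexive Banach space with a symmetric basis on which there are exactly $n$ closed operator ideals, the two trivial ones included.
\end{corollary}

\begin{proof}
Take $\ell_2$ for $n=3$, the space $X_{n-3}$ for finite $n\geq4$, and $X_\omega$ for $n=\aleph_0$.
\end{proof}

\begin{corollary}
Every strictly singular operator on $X_\kappa$ is compact. Identify two infinite-dimensional complemented subspaces of $X_\kappa$ if each is isomorphic to a complemented subspace of the other. Then the resulting classes, ordered by complemented embeddability, form a decreasing chain indexed by the ordinals $\al\leq\kappa$.
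\end{corollary}

\begin{proof}
By Theorem \ref{main}(1) and (2), a projection of infinite rank factors through each non-compact operator. For projections $P$ and $P'$, the range of $P$ is isomorphic to a complemented subspace of the range of $P'$ exactly when $P$ factors through $P'$. So the second assertion also follows from (1) and (2).
\end{proof}

\begin{remark}\label{open}
All ideals of the Calkin algebra of $X_\kappa$ are closed. By Baire's theorem, a Banach algebra with this property has no infinite strictly increasing sequence of ideals, which explains the direction of our chains. For a chain such as $[0,1]$, exact factorization would have to be supplemented by approximation in the operator norm. We do not know how to control that step. The existence of a space with an unconditional basis and exactly $\mathfrak c$ closed ideals therefore remains open.
\end{remark}

\end{document}
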